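\documentclass[12pt,journal,onecolumn,draftcls]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}

\newcommand{\eu}{\mathrm{e}}
\newcommand{\snr}{\mathsf{snr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Hm}{\mathbf{H}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\CN}{\mathcal{CN}}
\newcommand{\cI}{\mathcal{I}}

\title{On the Single-Crossing-Point Property in MIMO Rayleigh Fading and the Capacity Region of the Fading Broadcast Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Gaussian broadcast channel with i.i.d.\ Rayleigh fading, known to the receivers but not to the transmitter, is considered. Its ergodic capacity region is determined for any number of users, any number $M$ of transmit antennas, any common number $N$ of receive antennas, and any average Signal-to-Noise Ratios (SNRs). Superposition coding with isotropic Gaussian codebooks is optimal.

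The converse rests on a Single-Crossing-Point Property (SCPP) for fading channels. If an arbitrary input and an isotropic Gaussian input have the same ergodic mutual information at one SNR, then the arbitrary input has at least as much at every lower SNR and at most as much at every higher SNR. This statement is false for general fading laws. It is proved for Rayleigh fading by combining the classical SCPP of the Minimum Mean Square Error (MMSE) with a correlation inequality for Wishart eigenvalues and a concavity property of their truncated sum.

When either the transmitter or every receiver has one antenna, the capacity region is also found for all isotropic fading laws whose gains are ordered in hazard rate. This covers Rician, Nakagami, Weibull and log-normal gains with unequal path losses.
\end{abstract}

\section{Introduction}

The SCPP states that if the MMSE of an input in Gaussian noise equals $\frac{\beta}{1+\beta\snr_0}$ at $\snr_0$, then it is at most $\frac{\beta}{1+\beta\snr}$ for $\snr\ge\snr_0$. Together with the I-MMSE relationship \cite{IMMSE}, it gives a short converse for the Gaussian Broadcast Channel (BC) \cite{GWSV}. That argument uses the fact that each receiver operates at a single SNR.

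In the standard model of a wireless downlink this is not the case. Receiver $k$ observes
\begin{align}
\Y_k=\sqrt{\snr_k}\,\G_k\X+\Z_k,\qquad \snr_1\ge\dots\ge\snr_K>0, \label{eq:intro}
\end{align}
where $\G_k$ is an $N\times M$ matrix of i.i.d.\ complex Gaussian entries that the transmitter does not know. Each receiver then operates on $\min(M,N)$ eigenmodes whose SNRs are random, dependent and spread over $(0,\infty)$. The channel is degraded, so superposition coding is optimal. The difficulty is to find the optimal input distribution. To our knowledge this has been open even for $K=2$ and $M=N=1$.

\emph{The goal of this paper is to develop an SCPP for Rayleigh fading and to use it to find the capacity region of \eqref{eq:intro}.} Under a power constraint $P$, the region turns out to be the set of rates satisfying
\begin{align}
R_k\le \E\left[\log\frac{\det(\I+\beta_k\snr_k\G_k\G_k^*)}{\det(\I+\beta_{k-1}\snr_k\G_k\G_k^*)}\right],\qquad k\in[1:K], \label{eq:introregion}
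\end{align}
for some $0=\beta_0\le\beta_1\le\dots\le\beta_K=P/M$.

\subsection{Past Work}

The capacity region of the scalar Gaussian BC is due to Cover \cite{Cover} and Bergmans \cite{Bergmans73,Bergmans74}. The Multiple-Input Multiple-Output (MIMO) BC with fixed channel matrices was solved in \cite{WSS}, and the fading BC with channel knowledge at all terminals in \cite{LiGoldsmith}.

The fading BC with channel knowledge at the receivers only was studied by Tuninetti and Shamai \cite{TS}, and the optimality of Gaussian inputs was posed as a question in \cite{TSC}. Abbe and Zheng \cite{AbbeZheng} constructed a degraded fading BC on which Gaussian superposition is strictly suboptimal. Any proof of Gaussian optimality must therefore use the fading law.

For two single-antenna users and arbitrary fading laws, Tse and Yates \cite{TseYates} determined the capacity region to within a constant gap, which was reduced in \cite{YatesLei}. Outer bounds based on entropy power inequalities were given in \cite{JV,Farsani}. With several transmit antennas, Jafar and Goldsmith \cite{JG} bounded the isotropic vector BC by a scalar fading BC. The degrees of freedom of the MIMO BC without transmitter channel knowledge were found in \cite{HJSV,VV}. When all the SNRs in \eqref{eq:intro} are equal, the receivers are statistically identical and time division is optimal.

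The SCPP was proved in \cite{GWSV} and extended to parallel vector channels in \cite{BPPS}. It is closely related to the concavity of entropy power \cite{Costa}. Our starting point is the work of Dytso, Bustin, Tuninetti, Devroye, Poor and Shamai \cite{MMPE} on the minimum mean $p$-th error, where the SCPP is obtained by linearly combining an optimal estimator with a fresh observation. We apply that argument to one eigenmode at a time, treating the other eigenmodes as side information.

We also borrow two ideas from the theory of Wishart matrices. The ordered eigenvalues are positively dependent \cite{DH,KR}, by the Fortuin--Kasteleyn--Ginibre (FKG) inequality \cite{FKG}. Their mean density satisfies a first-order identity in terms of Laguerre functions \cite{HT}.

\subsection{Paper Outline and Main Contributions}

\begin{enumerate}
\item In Section~\ref{sec:def} we define the channel and the ergodic mutual information.

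\item In Section~\ref{sec:deficit} we study the difference between the mutual information of a Gaussian input and that of an arbitrary input on parallel channels:
\begin{itemize}
\item Proposition~\ref{prop:slopes} restates the classical SCPP as monotonicity of the slopes of this difference; and
\item Proposition~\ref{prop:layers} writes the difference as an integral over SNR levels.
\end{itemize}

\item In Section~\ref{sec:wishart} we study the Wishart eigenvalues $\lambda_i$:
\begin{itemize}
\item Proposition~\ref{prop:fkg} shows that they remain positively dependent after weighting by the number of eigenvalues above a level;
\item Proposition~\ref{prop:concave} shows that $\log\E\sum_i\min(\lambda_i,x)$ is concave in $\log x$ for all $M$ and $N$; and
\item Proposition~\ref{prop:u} derives the two-sided bound needed in the main proof.
\end{itemize}

\item In Section~\ref{sec:scpp}, Theorem~\ref{thm:scpp} gives the SCPP for MIMO Rayleigh fading.

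\item In Section~\ref{sec:app} we apply these tools to the fading BC:
\begin{itemize}
\item Theorem~\ref{thm:mimo} shows that \eqref{eq:introregion} is the capacity region, and Corollary~\ref{cor:shadow} adds shadowing; and
\item Theorem~\ref{thm:rankone} treats other fading laws when one side has a single antenna.
\end{itemize}
\end{enumerate}

\subsection{Notation}
\begin{itemize}
\item Logarithms are natural, $[1:K]=\{1,\dots,K\}$, and $[x]^+=\max(x,0)$;
\item $\wedge$ and $\vee$ denote the minimum and maximum, taken coordinatewise for vectors;
\item a function of a vector is \emph{nondecreasing} if it is nondecreasing in each coordinate;
\item $\mathbf{A}^*$ is the conjugate transpose of $\mathbf{A}$ and $\|\mathbf{A}\|$ is its Frobenius norm;
\item every noise term has i.i.d.\ $\CN(0,1)$ entries and is independent of the input, the fading and the auxiliary variables; and
\item $n=\min(M,N)$ and $a=|M-N|$, so that $n(n+a)=MN$.
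\end{itemize}

\section{Channel Model and Definitions}
\label{sec:def}

The fading is constant over a block of $T\ge1$ symbols and i.i.d.\ across blocks. Fast fading is the case $T=1$.

\begin{definition}\label{def:bc}
In each block of a \emph{fading BC} the transmitter sends $\X\in\mathbb{C}^{M\times T}$, and receiver $k\in[1:K]$ observes
\begin{align}
O_k=(\Hm_k,\ \Hm_k\X+\Z_k).
\end{align}
The matrix $\Hm_k$ is independent of the input, is nonzero almost surely, and satisfies $\E\|\Hm_k\|^2<\infty$. A code of $\ell$ blocks carries $K$ independent uniform messages, one for each receiver, with average energy at most $\ell TP$. The capacity region is the closure of the set of rates, in nats per symbol, that are achievable with vanishing average error probability.
\end{definition}

We call $\Hm_k$ \emph{isotropic} if $\Hm_k\mathbf{Q}$ has the law of $\Hm_k$ for every unitary $\mathbf{Q}$. Let
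\begin{align}
C_k(\beta):=\E\log\det(\I+\beta\Hm_k\Hm_k^*),
\end{align}
which is an increasing bijection of $[0,\infty)$.

\begin{definition}
The \emph{Gaussian superposition region} $\mathcal{R}_G$ is the set of nonnegative rates such that
\begin{align}
R_k\le C_k(\beta_k)-C_k(\beta_{k-1}),\qquad k\in[1:K], \label{eq:RG}
\end{align}
for some $0=\beta_0\le\beta_1\le\dots\le\beta_K=P/M$.
\end{definition}

\begin{definition}
Let $\G$ be an $N\times M$ matrix with i.i.d.\ $\CN(0,1)$ entries. For a pair $(U,\X)$ independent of $\G$, with $\E\|\X\|^2<\infty$, the \emph{ergodic mutual information} at SNR $t$ is
\begin{align}
\cI(t):=\frac1T\, I(\X;\sqrt{t}\,\G\X+\Z\mid \G,U).
\end{align}
We also write $C(t):=\E\log\det(\I+t\G\G^*)$.
\end{definition}

An input with i.i.d.\ $\CN(0,\beta)$ entries, independent of $U$, has $\cI(t)=C(\beta t)$.

\section{Properties of the Information Deficit}
\label{sec:deficit}

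In this section there is no fading. Let $\X_1,\dots,\X_n\in\mathbb{C}^T$ be bounded random vectors, arbitrarily dependent on each other and on a variable $U$. For $\gamma\in[0,\infty)^n$ let $\Y_i=\sqrt{\gamma_i}\,\X_i+\Z_i$, and define
\begin{align}
J(\gamma)&:=\frac1T\,I(\X_1,\dots,\X_n;\Y_1,\dots,\Y_n\mid U),\\
m_i(\gamma)&:=\frac1T\,\E\big\|\X_i-\E[\X_i\mid\Y_1,\dots,\Y_n,U]\big\|^2 .
\end{align}
The functions $m_i$ are bounded. They are continuous by Bayes' formula and dominated convergence. The I-MMSE relationship \cite{IMMSE}, applied conditionally on $U$ and $(\Y_j)_{j\ne i}$, gives $\partial J/\partial\gamma_i=m_i$.

\subsection{Monotonicity of the Slopes}

Fix $\beta\ge0$. We define the \emph{information deficit} and a change of the SNR variable by
\begin{align}
D(\gamma):=\sum_{i=1}^n\log(1+\beta\gamma_i)-J(\gamma),\qquad \rho(x):=\frac{x}{1+\beta x}.
\end{align}
Since $\rho'(x)=(1+\beta x)^{-2}$, we have $\partial D/\partial\gamma_i=v_i(\gamma)\rho'(\gamma_i)$, where
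\begin{align}
v_i(\gamma):=\beta(1+\beta\gamma_i)-(1+\beta\gamma_i)^2\,m_i(\gamma). \label{eq:v}
\end{align}

\begin{prop}\label{prop:slopes}
Each $v_i$ is nondecreasing on $[0,\infty)^n$.
\end{prop}

\begin{proof}
We first recall the proof of the SCPP in \cite{MMPE}. Raising $\gamma_i$ by $\Delta>0$ is equivalent to providing an extra observation $\Y'=\sqrt\Delta\,\X_i+\Z'$. Let $\hat\X_i$ be the conditional mean before this observation is provided. The estimator $\alpha\hat\X_i+(1-\alpha)\Y'/\sqrt\Delta$ has normalized error $\alpha^2m_i+(1-\alpha)^2/\Delta$. Taking $\alpha=1/(1+\Delta m_i)$ gives
\begin{align}
m_i(\gamma+\Delta\mathbf{e}_i)\le\frac{m_i(\gamma)}{1+\Delta\,m_i(\gamma)}, \label{eq:classical}
\end{align}
where $\mathbf{e}_i$ is the $i$-th unit vector.

Applying \eqref{eq:classical} from $\gamma_i=0$ shows that $\gamma_im_i(\gamma)<1$. Hence $m_i=\sigma/(1+\sigma\gamma_i)$ for a unique $\sigma=\sigma(\gamma)\ge0$. By \eqref{eq:classical}, $\sigma$ is nonincreasing in $\gamma_i$. It is also nonincreasing in $\gamma_j$ for $j\ne i$, because $m_i$ is. Substituting in \eqref{eq:v},
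\begin{align}
v_i=\frac{(\beta-\sigma)(1+\beta\gamma_i)}{1+\sigma\gamma_i}.
\end{align}
The partial derivatives of this expression in $\gamma_i$ and in $\sigma$ are
\[
\frac{(\beta-\sigma)^2}{(1+\sigma\gamma_i)^2}\ge0
\qquad\text{and}\qquad
-\frac{(1+\beta\gamma_i)^2}{(1+\sigma\gamma_i)^2}<0,
\]
respectively, and the claim follows.
\end{proof}

\subsection{A Representation by SNR Levels}

For $x>0$ let
\begin{align}
\nu_x(\gamma):=\#\{i:\gamma_i>x\},\qquad 
V_x(\gamma):=v_n(\gamma_1\wedge x,\dots,\gamma_{n-1}\wedge x,\,x). \label{eq:nuV}
\end{align}
By Proposition~\ref{prop:slopes}, $V_x(\gamma)$ is nondecreasing in $(x,\gamma)$. It is also continuous, and \eqref{eq:v} gives
\begin{align}
|V_x(\gamma)|\le B(1+x)^2 \label{eq:Vbound}
\end{align}
for a constant $B$ that does not depend on $x$ or $\gamma$.

\begin{prop}\label{prop:layers}
If $J$ is a symmetric function, then for $0<\gamma_1\le\dots\le\gamma_n$,
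\begin{align}
D(\gamma)=\int_0^\infty \nu_x(\gamma)\,V_x(\gamma)\,\rho'(x)\,dx .
\end{align}
\end{prop}

\begin{proof}
Follow the path $x\mapsto(\gamma_1\wedge x,\dots,\gamma_n\wedge x)$ from the origin, where $D=0$, to $\gamma$. At level $x<\gamma_n$ exactly $\nu_x(\gamma)$ coordinates are moving. They all equal $x$, and the $n$-th coordinate is among them. By symmetry, each contributes $V_x(\gamma)\rho'(x)$ to the derivative of $D$ along the path.
\end{proof}

\section{Properties of the Wishart Spectrum}
\label{sec:wishart}

Let $\lambda_1<\dots<\lambda_n$ be the nonzero eigenvalues of $\G^*\G$. The eigenmode SNRs $\gamma=t\lambda$ have the density \cite{Telatar}
\begin{align}
p_t(\gamma)=c_{M,N}\,t^{-MN}\prod_{i<j}\big([\gamma_j-\gamma_i]^+\big)^2\prod_{i=1}^n\gamma_i^{a}\,\eu^{-\gamma_i/t},\qquad\gamma\in(0,\infty)^n. \label{eq:pt}
\end{align}
We write $\E_t$ for expectation under $p_t$. Let $q$ be the sum of the $n$ marginal densities of $\lambda$, and put
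\begin{align}
r(x):=x\,q(x),\qquad F(x):=\int_x^\infty q(y)\,dy .
\end{align}
Then $\E_t[\nu_x]=F(x/t)$ and $t\,\partial_tF(x/t)=r(x/t)$. Both $F$ and $r$ are positive on $(0,\infty)$ and decay exponentially.

\subsection{Positive Dependence}

For $t,x>0$ let $Q_{t,x}$ be the probability measure with density $\nu_x(\gamma)p_t(\gamma)/F(x/t)$.

\begin{prop}\label{prop:fkg}
Any two nondecreasing square-integrable functions have nonnegative covariance under $Q_{t,x}$.
\end{prop}

\begin{proof}
The FKG inequality for densities \cite{FKG,KR} gives this conclusion for any probability density $f$ on $(0,\infty)^n$ that satisfies
\begin{align}
f(\gamma\vee\gamma')f(\gamma\wedge\gamma')\ge f(\gamma)f(\gamma')\quad\text{for all }\gamma,\gamma'. \label{eq:mtp}
\end{align}
Each factor of \eqref{eq:pt} satisfies \eqref{eq:mtp}, since it is either a function of one coordinate or a log-concave function of a difference of two coordinates. Hence so does $p_t$.

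For $f\propto\nu_xp_t$ we only need to consider $\gamma$ and $\gamma'$ that are both in increasing order, since otherwise the right side of \eqref{eq:mtp} is zero. For such vectors
\[
\nu_x(\gamma\vee\gamma')=\nu_x(\gamma)\vee\nu_x(\gamma'),\qquad
\nu_x(\gamma\wedge\gamma')=\nu_x(\gamma)\wedge\nu_x(\gamma'),
\]
so the factor $\nu_x$ satisfies \eqref{eq:mtp} with equality.
\end{proof}

\subsection{Concavity of the Truncated Trace}

Define
\begin{align}
A(x):=\int_0^xr(y)\,dy,\qquad L(x):=\int_0^xF(y)\,dy=\E\sum_{i=1}^n(\lambda_i\wedge x).
\end{align}
Integration by parts gives $L=A+xF$.

\begin{prop}\label{prop:concave}
For all $M,N\ge1$ and $x>0$,
\begin{align}
\frac{r(x)}{F(x)}\ge\frac{A(x)}{L(x)}. \label{eq:concave}
\end{align}
Equivalently, $A/L$ is nondecreasing, that is, $\log L$ is concave in $\log x$.
\end{prop}

\begin{proof}
See Appendix~\ref{app:concave}.
\end{proof}

\subsection{A Two-Sided Bound}

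With $\rho$ as in Section~\ref{sec:deficit}, let
\begin{align}
g(t):=\frac{\partial}{\partial\beta}C(\beta t)=\E_t\sum_{i=1}^n\rho(\gamma_i)=\int_0^\infty F(x/t)\rho'(x)\,dx>0. \label{eq:g}
\end{align}
For fixed $t>0$, let $\kappa:=tg'(t)/g(t)$ and
\begin{align}
u(x):=\int_x^\infty\big(r(y/t)-\kappa F(y/t)\big)\rho'(y)\,dy. \label{eq:udef}
\end{align}
The definition of $\kappa$ means that $u(0)=0$.

\begin{prop}\label{prop:u}
For all $\beta\ge0$ and $t,x>0$,
\begin{align}
0\le u(x)\le x\rho'(x)F(x/t).
\end{align}
\end{prop}

\begin{proof}
See Appendix~\ref{app:u}.
\end{proof}

\section{The SCPP in Rayleigh Fading}
\label{sec:scpp}

We now combine the results of the last two sections.

\begin{theorem}\label{thm:scpp}
For all $M,N,T\ge1$, all $(U,\X)$ with $\E\|\X\|^2<\infty$, and all $\beta\ge0$, the function
\begin{align}
t\longmapsto\frac{C(\beta t)-\cI(t)}{g(t)} \label{eq:ratio}
\end{align}
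is nondecreasing on $(0,\infty)$. In particular, if $\cI(\snr_0)=C(\beta\,\snr_0)$ for some $\snr_0>0$, then
\begin{subequations}
\begin{align}
\cI(\snr)&\ge C(\beta\,\snr)\quad\text{for }\snr\le\snr_0, \label{eq:below}\\
\cI(\snr)&\le C(\beta\,\snr)\quad\text{for }\snr\ge\snr_0.
\end{align}
\end{subequations}
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to bounded inputs.} Let $E$ be the indicator of $\{\|\X\|\le R\}$. Replacing $U$ by $(U,E)$ changes $T\cI(t)$ by at most $H(E)$. Replacing $\X$ by $E\X$ then changes it by at most $tN\,\E[\|\X\|^2(1-E)]$. Both quantities vanish as $R\to\infty$, and monotonicity is preserved by pointwise limits. We may therefore assume that $\X$ is bounded.

\emph{Step 2: reduction to parallel channels.} By unitary invariance we may take $\G=\mathbf{\Psi}\,\mathrm{diag}(\sqrt\lambda)\,\mathbf{\Theta}^*$. Here $\mathbf{\Psi}$, $\lambda$ and $\mathbf{\Theta}$ are independent, and $\mathbf{\Psi}$ and $\mathbf{\Theta}$ are uniformly distributed matrices with $n$ orthonormal columns.

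Apply Section~\ref{sec:deficit} to the $n$ rows of $\mathbf{\Theta}^*\X$, with conditioning variable $(U,\mathbf{\Theta})$. The resulting function $J$ is symmetric, because permuting the columns of $\mathbf{\Theta}$ does not change its law. Multiplying the channel output by $\mathbf{\Psi}^*$ gives a sufficient statistic, so $\cI(t)=\E_t[J]$. By Proposition~\ref{prop:layers},
\begin{align}
d(t):=C(\beta t)-\cI(t)=\E_t[D]=\int_0^\infty F(x/t)\,\zeta(t,x)\,\rho'(x)\,dx, \label{eq:d}
\end{align}
where
\begin{align}
\zeta(t,x):=\frac{\E_t[\nu_xV_x]}{F(x/t)}=\int V_x\,dQ_{t,x}.
\end{align}

\emph{Step 3: two monotonicity properties of $\zeta$.} The function $\zeta$ is continuous, and it depends on $t$ only through the density \eqref{eq:pt}. Differentiating that density and using Proposition~\ref{prop:fkg}, we get
\begin{align}
\psi(t,x):=t\,\partial_t\zeta(t,x)=\frac1t\,\Cov_{Q_{t,x}}\Big(V_x,\sum_{i=1}^n\gamma_i\Big)\ge0. \label{eq:psi}
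\end{align}
The function $\psi$ is also continuous.

Next, for $c\ge1$ we have $\nu_{cx}(c\gamma)=\nu_x(\gamma)$ and $V_{cx}(c\gamma)\ge V_x(\gamma)$. Hence
\begin{align}
\zeta(t,cx)\ge\zeta(t/c,x).
\end{align}
Letting $c\downarrow1$ shows that the lower right derivative of $\zeta(t,\cdot)$ at $x$ is at least $-\psi(t,x)/x$. By continuity,
\begin{align}
x\longmapsto\zeta(t,x)+\int_1^x\frac{\psi(t,y)}{y}\,dy\quad\text{is nondecreasing.} \label{eq:xmono}
\end{align}

\emph{Step 4: the derivative of the ratio.} We have
\[
t\,\partial_t\E_t[\nu_xV_x]=\E_t\Big[\nu_xV_x\Big(\frac1t\sum_i\gamma_i-MN\Big)\Big].
\]
By \eqref{eq:Vbound} and the Cauchy--Schwarz inequality, this is bounded and decays exponentially in $x$, locally uniformly in $t$. We may therefore differentiate \eqref{eq:d} under the integral sign. With $\kappa$ and $u$ as in \eqref{eq:udef},
\begin{align*}
t\,g(t)\Big(\frac dg\Big)'(t)&=t\,d'(t)-\kappa\,d(t)\\
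&\stackrel{a)}{=}-\int_0^\infty u'(x)\,\zeta(t,x)\,dx+\int_0^\infty F(x/t)\,\psi(t,x)\,\rho'(x)\,dx\\
&\stackrel{b)}{\ge}\int_0^\infty\Big(F(x/t)\rho'(x)-\frac{u(x)}{x}\Big)\psi(t,x)\,dx\\
&\stackrel{c)}{\ge}0.
\end{align*}
Here a) is the product rule. Step b) is an integration by parts that uses $u\ge0$ and \eqref{eq:xmono}. Its boundary terms vanish because $u(0)=0$, $u$ decays exponentially, and $|\zeta|\le B(1+x)^2$. Step c) uses \eqref{eq:psi} and the upper bound in Proposition~\ref{prop:u}.

Thus \eqref{eq:ratio} is nondecreasing. The last two claims follow because $g>0$.
\end{proof}

\begin{remark}
By the I-MMSE relationship, $\cI'(t)$ is the normalized MMSE of $\G\X$ given the output, $\G$ and $U$. Theorem~\ref{thm:scpp} therefore implies that, among all inputs with a given ergodic mutual information, the isotropic Gaussian input has the largest MMSE.
\end{remark}

\begin{remark}
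In agreement with \cite{AbbeZheng}, Theorem~\ref{thm:scpp} fails for general fading laws. Take $M=N=T=1$, and let the power gain equal $s$ with probability $\frac14$ and $1$ otherwise. Let $U$ be a fair bit that selects between a $\CN(0,1)$ input and the zero input. With $C$ and $\cI$ defined for this law, $\cI=C/2$. As $s\to\infty$, the solution of $C(\beta)=\cI(1)$ is of order $s^{-1/2}$. Then $\beta C'(\beta)\to\frac14$ while $\cI'(1)\to\frac5{16}$, so the curves cross in the wrong direction.
\end{remark}

\section{Applications}
\label{sec:app}

\subsection{A Sufficient Condition for Gaussian Optimality}

The next result is the converse argument of Bergmans \cite{Bergmans74}, with the entropy power inequality replaced by a hypothesis.

\begin{prop}\label{prop:converse}
Consider a fading BC with isotropic matrices $\Hm_k$, in which $O_{k+1}$ is a stochastically degraded version of $O_k$ for every $k<K$. Suppose that for every $k<K$, every $\beta\ge0$ and every $(U,\X)$ independent of the fading with $\X$ bounded,
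\begin{align}
\frac1TI(\X;O_k\mid U)=C_k(\beta)\quad\Longrightarrow\quad\frac1TI(\X;O_{k+1}\mid U)\ge C_{k+1}(\beta). \label{eq:hyp}
\end{align}
Then the capacity region is $\mathcal{R}_G$.
\end{prop}

\begin{proof}
See Appendix~\ref{app:converse}.
\end{proof}

\subsection{Capacity Region of the MIMO Rayleigh Fading BC}

\begin{theorem}\label{thm:mimo}
Let $\Hm_k=\sqrt{\snr_k}\,\G_k$, where $\snr_1\ge\dots\ge\snr_K>0$ and each $\G_k$ is an $N\times M$ matrix with i.i.d.\ $\CN(0,1)$ entries. For all $K,M,N,T\ge1$ and $P>0$, the capacity region is the set of nonnegative rates such that
\begin{align}
R_k\le C(\beta_k\snr_k)-C(\beta_{k-1}\snr_k),\qquad k\in[1:K],
\end{align}
for some $0=\beta_0\le\beta_1\le\dots\le\beta_K=P/M$.
\end{theorem}

\begin{proof}
Multiply both components of $O_k$ by $\sqrt{\snr_{k+1}/\snr_k}$, and add independent Gaussian noise to the second to restore unit noise variance. The result has the conditional law of $O_{k+1}$ given $\X$, so the channel is degraded. Condition \eqref{eq:hyp} is \eqref{eq:below} with $\snr_0=\snr_k$ and $\snr=\snr_{k+1}$. Proposition~\ref{prop:converse} now applies.
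\end{proof}

The region does not depend on the block length $T$. For $M=N=1$ it is given in terms of the exponential integral by $C(t)=\eu^{1/t}\int_{1/t}^\infty\eu^{-y}y^{-1}dy$.

Theorem~\ref{thm:scpp} also allows the path losses to be random.

\begin{corollary}\label{cor:shadow}
Let $\Hm_k=\sqrt{S_k}\,\G_k$, where $\G_k$ is as in Theorem~\ref{thm:mimo} and $S_k$ is independent of $\G_k$, with finite mean and a positive density $f_k$ on $(0,\infty)$. If $f_{k+1}/f_k$ is nonincreasing for every $k<K$, then the capacity region is $\mathcal{R}_G$.
\end{corollary}

\begin{proof}
Given $\Hm_k$, the variable $S_k$ is independent of the input and the noise, so we may assume that the receiver knows it. The hypothesis implies that the gains can be coupled with $S_{k+1}\le S_k$. The channel is then degraded, as in Theorem~\ref{thm:mimo}.

With $d$ as in \eqref{eq:d}, condition \eqref{eq:hyp} says that $\E[d(S_k)]=0$ implies $\E[d(S_{k+1})]\le0$. This is trivial if $d\equiv0$. Otherwise $d$ takes both signs, and by Theorem~\ref{thm:scpp} there is an $s_0\in(0,\infty)$ such that $d\le0$ below $s_0$ and $d\ge0$ above it. With $h=f_{k+1}/f_k$,
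\[
\E[d(S_{k+1})]=\int_0^\infty d(s)\big(h(s)-h(s_0)\big)f_k(s)\,ds\le0. \qedhere
\]
\end{proof}

The hypothesis holds, for example, for log-normal shadowing with a common spread and arbitrary medians.

\subsection{General Fading Laws with a Single Antenna on One Side}

When $n=1$ there is only one eigenmode, and the classical SCPP is enough.

\begin{theorem}\label{thm:rankone}
Suppose that either $M=1$, or each $\Hm_k$ is an isotropic $1\times M$ vector. Let $S_k=\|\Hm_k\|^2$ and $F_k(s)=\mathbb{P}[S_k>s]$. Assume that the gains are ordered in hazard rate, that is, for every $k<K$,
\begin{align}
F_{k+1}=h_kF_k\quad\text{for a nonincreasing }h_k:[0,\infty)\to[0,1]. \label{eq:hr}
\end{align}
Then the capacity region is $\mathcal{R}_G$, with $C_k(\beta)=\E\log(1+\beta S_k)$.
\end{theorem}

\begin{proof}
If $M=1$, maximal ratio combining followed by a uniform phase rotation reduces the first case to the second. We may thus write $\Hm_k=\sqrt{S_k}\,\theta^*$, with $\theta$ uniform on the unit sphere and independent of $S_k$. Since $F_{k+1}\le F_k$, the channel is degraded.

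Apply Section~\ref{sec:deficit} with $n=1$, input $\theta^*\X$ and conditioning variable $(U,\theta)$. For every $j$,
\begin{align}
C_j(\beta)-\frac1TI(\X;O_j\mid U)=\E[D(S_j)]=\int_0^\infty F_j(s)\,v_1(s)\,\rho'(s)\,ds. \label{eq:rankone}
\end{align}
By Proposition~\ref{prop:slopes} there is an $s_0\in[0,\infty]$ such that $v_1\le0$ below $s_0$ and $v_1\ge0$ above it. If \eqref{eq:rankone} vanishes for $j=k$, then for $j=k+1$ it equals
\[
\int_0^\infty\big(h_k(s)-h_k(s_0)\big)F_k(s)\,v_1(s)\,\rho'(s)\,ds\le0,
\]
where $h_k(\infty)$ is understood as a limit. This proves \eqref{eq:hyp}.
\end{proof}

Condition \eqref{eq:hr} holds whenever $S_k$ has the law of $\snr_kS$, with $\snr_1\ge\dots\ge\snr_K$, and $\log\mathbb{P}[S>s]$ is concave in $\log s$. It is enough that either $S$ or $\log S$ have a log-concave density. The first alternative covers Rician gains, and the second covers Nakagami, Weibull and log-normal gains. Condition \eqref{eq:hr} also holds for Rayleigh fading with $M=1$, $\snr_1\ge\dots\ge\snr_K$, and unequal numbers $N_1\ge\dots\ge N_K$ of receive antennas.

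\section{Concluding Remarks}

We have shown that the ergodic mutual information of the i.i.d.\ Rayleigh MIMO channel has a single-crossing property with respect to isotropic Gaussian inputs. This gives the capacity region of the corresponding BC without channel knowledge at the transmitter. Besides isotropy and regularity, the proof uses the fading law in only two places: the monotonicity \eqref{eq:psi} and the concavity in Proposition~\ref{prop:concave}.

Three cases are not settled here. The first is a transmitter with $M>1$ antennas and receivers with unequal numbers of antennas. The second is fading that is correlated across blocks. The third is the non-degraded fading BC, for which even the form of an optimal scheme is unknown.

\appendices

\section{Proof of Proposition~\ref{prop:concave}}
\label{app:concave}

The equivalences in the statement follow from $A'=r$, $L'=F$ and $xL'/L=1-A/L$. Since $L=A+xF$, inequality \eqref{eq:concave} is the same as
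\begin{align}
\frac{r(x)}{F(x)}+\frac{x\,r(x)}{A(x)}\ge1. \label{eq:target}
\end{align}
Let $b=\sqrt{MN}$, $c=M+N=2n+a$, and $x_\pm=c\pm2b=(\sqrt M\pm\sqrt N)^2$. Note that $x_+x_-=a^2$ and $x_+\ge4$. We prove \eqref{eq:target} separately outside and inside the interval $(x_-,x_+)$.

\subsection{Laguerre Identities}

Let $\varphi_j(x)=(-1)^j\sqrt{j!/(j+a)!}\;x^{a/2}\eu^{-x/2}L_j^{(a)}(x)$ be the orthonormal Laguerre functions. Then $q=\sum_{j=0}^{n-1}\varphi_j^2$ \cite{Telatar}. The Christoffel--Darboux formula, the differentiation formulas and the Laguerre differential equation \cite[Section 5.1]{Szego} read
\begin{subequations}
\begin{align}
q&=b\,(\varphi_n'\varphi_{n-1}-\varphi_n\varphi_{n-1}'), \label{eq:cd}\\
x\varphi_n'&=-\tfrac{x-c}{2}\,\varphi_n+b\,\varphi_{n-1},\qquad 
x\varphi_{n-1}'=\tfrac{x-c}{2}\,\varphi_{n-1}-b\,\varphi_n, \label{eq:ladder}\\
x(x\varphi_j')'&=\Omega_j\varphi_j,\qquad \Omega_j(x)=\tfrac14\big(x^2-2(2j+a+1)x+a^2\big). \label{eq:ode}
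\end{align}
\end{subequations}
From \eqref{eq:cd} and \eqref{eq:ladder} we obtain (compare \cite{HT})
\begin{align}
r=b^2(\varphi_n^2+\varphi_{n-1}^2)-b(x-c)\varphi_n\varphi_{n-1},\qquad r'=-b\,\varphi_n\varphi_{n-1}.
\end{align}
Consequently,
\begin{align*}
r+(x_+-x)r'=b^2(\varphi_n-\varphi_{n-1})^2,\qquad r-(x-x_-)r'=b^2(\varphi_n+\varphi_{n-1})^2 .
\end{align*}
Both right sides are nonnegative, so
\begin{align}
\frac{r(x)}{x_+-x}\ \text{is nondecreasing on }(0,x_+),\qquad
\frac{r(x)}{x-x_-}\ \text{is nonincreasing on }(x_-,\infty). \label{eq:twomono}
\end{align}

\subsection{Outside the Interval}

For $j\le n-1$ we have $4\Omega_j(x)\ge(x-x_-)(x-x_+)+2x$. Hence $\Omega_j(x)\ge x/2$ outside $(x_-,x_+)$. Let $\tilde q(z)=q(\eu^z)$. By \eqref{eq:ode}, for $x=\eu^z\notin(x_-,x_+)$,
\begin{align}
\tilde q''(z)=2\sum_{j<n}\big((x\varphi_j')^2+\Omega_j\varphi_j^2\big)\ge x\,\tilde q(z). \label{eq:convex}
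\end{align}

If $x_->0$, then $\tilde q$ is convex and bounded on $(-\infty,\log x_-]$, and is therefore nondecreasing there. This gives
\begin{align}
A(x)\le\tfrac12\,x\,r(x),\qquad 0\le x\le x_-, \label{eq:left}
\end{align}
which is trivial if $x_-=0$.

On $[\log x_+,\infty)$, inequality \eqref{eq:convex} gives $\tilde q''\ge4\tilde q$. The function $w=\tilde q'+2\tilde q$ thus satisfies $w'\ge2w$. Since $w$ tends to zero at infinity, it is nowhere positive on this half-line. Hence $q(y)\le q(x)(x/y)^2$ for $y\ge x\ge x_+$, and integrating over $y$ gives
\begin{align}
F(x)\le r(x),\qquad x\ge x_+. \label{eq:right}
\end{align}
Each of \eqref{eq:left} and \eqref{eq:right} implies \eqref{eq:target} in its range.

\subsection{Inside the Interval}

Let $W=x_+-x_-$ and write $x=x_-+\eta W$ with $0<\eta<1$.

By \eqref{eq:twomono}, $r(y)\le r(x)(y-x_-)/(\eta W)$ for $y\ge x$. In particular, $q(y)\le r(x)/(\eta W)$ for $y\ge x$, and $r(x_+)\le r(x)/\eta$. With \eqref{eq:right},
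\begin{align}
F(x)=\int_x^{x_+}q(y)\,dy+F(x_+)\le\frac{1-\eta}{\eta}\,r(x)+\frac{r(x)}{\eta}=\frac{2-\eta}{\eta}\,r(x). \label{eq:Fin}
\end{align}

Again by \eqref{eq:twomono}, $r(y)\le r(x)(x_+-y)/((1-\eta)W)$ for $y\le x$. With \eqref{eq:left},
\begin{align}
A(x)\le\frac{x_-\,r(x_-)}{2}+\int_{x_-}^xr(y)\,dy
\le\frac{x_-+\eta(2-\eta)W}{2(1-\eta)}\,r(x)
\le\frac{2-\eta}{2(1-\eta)}\,x\,r(x). \label{eq:Ain}
\end{align}
Combining \eqref{eq:Fin} and \eqref{eq:Ain},
\[
\frac{r(x)}{F(x)}+\frac{x\,r(x)}{A(x)}\ge\frac{\eta}{2-\eta}+\frac{2(1-\eta)}{2-\eta}=1,
\]
which is \eqref{eq:target}.

\section{Proof of Proposition~\ref{prop:u}}
\label{app:u}

\subsection{The Lower Bound}

Let $w(y)=t\rho'(ty)$, which is positive, bounded and nonincreasing. Define
\[
A_w(x)=\int_0^xr(y)w(y)\,dy,\qquad L_w(x)=\int_0^xF(y)w(y)\,dy .
\]
Write $w(y)=\mu((y,\infty])$ for a finite measure $\mu$ on $(0,\infty]$. By Fubini's theorem and Proposition~\ref{prop:concave},
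\begin{align*}
A_w(x)=\int A(x\wedge z)\,\mu(dz)\le\frac{A(x)}{L(x)}\int L(x\wedge z)\,\mu(dz)\le\frac{r(x)}{F(x)}\,L_w(x).
\end{align*}
Since $A_w'/L_w'=r/F$, the ratio $A_w/L_w$ is nondecreasing. Its limit at infinity is $tg'(t)/g(t)=\kappa$. Using $u(0)=0$, we conclude that
\[
u(x)=\kappa L_w(x/t)-A_w(x/t)\ge0 .
\]

\subsection{The Upper Bound}

Write $\rho_i=\rho(\gamma_i)$ and $\rho_x=\rho(x)$. Since $y\rho'(y)=\rho(y)(1-\beta\rho(y))$, definition \eqref{eq:udef} becomes
\begin{align}
u(x)=\E_t\sum_{i:\gamma_i>x}\big(\rho_i(1-\beta\rho_i)-\kappa(\rho_i-\rho_x)\big).
\end{align}
Subtracting $x\rho'(x)F(x/t)=\rho_x(1-\beta\rho_x)\,\E_t[\nu_x]$ gives
\begin{align}
u(x)-x\rho'(x)F(x/t)&=\E_t\sum_i[\rho_i-\rho_x]^+\,(1-\beta\rho_i-\beta\rho_x-\kappa)\notag\\
&\le\E_t\sum_i\rho_i\,\Big[1-\frac{\rho_x}{\rho_i}\Big]^+(1-\beta\rho_i-\kappa). \label{eq:cheb}
\end{align}
Consider the finite measure $f\mapsto\E_t\sum_i\rho_if(\gamma_i)$ on $(0,\infty)$. The function $[1-\rho_x/\rho(y)]^+$ is nondecreasing in $y$. The function $1-\beta\rho(y)-\kappa$ is nonincreasing, and its integral is $u(0)=0$. By Chebyshev's inequality for oppositely ordered functions, \eqref{eq:cheb} is at most zero.

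\section{Proof of Proposition~\ref{prop:converse}}
\label{app:converse}

\subsection{Achievability}

Let $\X=\sum_k\X^{(k)}$, where the layers are independent and $\X^{(k)}$ has i.i.d.\ $\CN(0,\beta_k-\beta_{k-1})$ entries. On a degraded BC, superposition coding \cite{Cover,Bergmans73} achieves
\[
R_k=\frac1T\,I\big(\X^{(k)};O_k\mid\X^{(k+1)},\dots,\X^{(K)}\big)=C_k(\beta_k)-C_k(\beta_{k-1}).
\]

\subsection{Converse}

The capacity region depends only on the marginal channels, so we may assume that $\X\to O_1\to\dots\to O_K$ is a Markov chain in each block. Consider a code of $\ell$ blocks with messages $W_1,\dots,W_K$. Following the standard argument for degraded channels \cite{Gallager}, define for block $i$
\[
U_{k,i}=(W_{k+1},\dots,W_K,\,O_k^{i-1},\dots,O_K^{i-1}),\quad k\in[1:K],\qquad U_{0,i}=(W_1,U_{1,i}).
\]
Then $U_{k,i}$ is a function of $U_{k-1,i}$, and the input $\X_i$ of block $i$ is a function of $U_{0,i}$. Moreover, $U_{0,i}$ is independent of the fading and noise of block $i$. For some $\epsilon_\ell\to0$,
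\begin{align*}
\ell T(R_k-\epsilon_\ell)&\stackrel{a)}{\le}I(W_k;O_k^\ell,\dots,O_K^\ell\mid W_{k+1},\dots,W_K)\\
&\stackrel{b)}{\le}\sum_{i=1}^\ell I(U_{k-1,i};O_{k,i}\mid U_{k,i})\\
&\stackrel{c)}{=}\sum_{i=1}^\ell\big(I(\X_i;O_{k,i}\mid U_{k,i})-I(\X_i;O_{k,i}\mid U_{k-1,i})\big).
\end{align*}
Here a) is Fano's inequality, b) uses the chain rule and degradedness, and c) uses the Markov chain $U_{k,i}\to U_{k-1,i}\to\X_i\to O_{k,i}$.

Choose $i$ uniformly at random, and put $\X=\X_i$ and $U_k=(i,U_{k,i})$. The input $\X$ takes finitely many values and satisfies $\E\|\X\|^2\le TP$. Set $\beta_0=0$ and define $\beta_k$ by
\[
\frac1TI(\X;O_k\mid U_k)=C_k(\beta_k),\qquad k\in[1:K].
\]
We claim that
\[
C_k(\beta_k)\ge\frac1TI(\X;O_k\mid U_{k-1})\ge C_k(\beta_{k-1}).
\]
The first inequality follows from the Markov chain used in c). The second is trivial for $k=1$. For $k\ge2$ it is \eqref{eq:hyp} applied to receivers $k-1$ and $k$ with $U=U_{k-1}$. Therefore $\beta_{k-1}\le\beta_k$ and
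\[
R_k-\epsilon_\ell\le C_k(\beta_k)-C_k(\beta_{k-1}).
\]

It remains to bound $\beta_K$. Let $\mathbf{K}=\E[\X\X^*]/T$, whose trace is at most $P$. The Gaussian maximum entropy bound, followed by isotropy and the concavity of $\log\det$ as in \cite{Telatar}, gives
\[
C_K(\beta_K)\le\E\log\det(\I+\Hm_K\mathbf{K}\Hm_K^*)\le C_K(P/M).
\]
Hence $\beta_K\le P/M$, and raising $\beta_K$ to $P/M$ only relaxes the bound on $R_K$. Since $\mathcal{R}_G$ is closed, letting $\ell\to\infty$ shows that every achievable rate tuple lies in $\mathcal{R}_G$.

\begin{thebibliography}{99}

\bibitem{IMMSE} D.~Guo, S.~Shamai, and S.~Verd\'u, ``Mutual information and minimum mean-square error in Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~51, no.~4, 2005.

\bibitem{GWSV} D.~Guo, Y.~Wu, S.~Shamai, and S.~Verd\'u, ``Estimation in Gaussian noise: Properties of the minimum mean-square error,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, no.~4, 2011.

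\bibitem{Cover} T.~M. Cover, ``Broadcast channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~18, no.~1, 1972.

\bibitem{Bergmans73} P.~P. Bergmans, ``Random coding theorem for broadcast channels with degraded components,'' \emph{IEEE Trans. Inf. Theory}, vol.~19, no.~2, 1973.

\bibitem{Bergmans74} P.~P. Bergmans, ``A simple converse for broadcast channels with additive white Gaussian noise,'' \emph{IEEE Trans. Inf. Theory}, vol.~20, no.~2, 1974.

\bibitem{WSS} H.~Weingarten, Y.~Steinberg, and S.~Shamai, ``The capacity region of the Gaussian multiple-input multiple-output broadcast channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, no.~9, 2006.

\bibitem{LiGoldsmith} L.~Li and A.~J. Goldsmith, ``Capacity and optimal resource allocation for fading broadcast channels, Part I: Ergodic capacity,'' \emph{IEEE Trans. Inf. Theory}, vol.~47, no.~3, 2001.

\bibitem{TS} D.~Tuninetti and S.~Shamai, ``On two-user fading Gaussian broadcast channels with perfect channel state information at the receivers,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, 2003.

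\bibitem{TSC} D.~Tuninetti, S.~Shamai, and G.~Caire, ``Scalar fading Gaussian broadcast channels with perfect receiver CSI: Is Gaussian input optimal?'' in \emph{Information Theory and Applications Workshop}, 2007.

\bibitem{AbbeZheng} E.~Abbe and L.~Zheng, ``A coordinate system for Gaussian networks,'' \emph{IEEE Trans. Inf. Theory}, vol.~58, no.~2, 2012.

\bibitem{TseYates} D.~N.~C. Tse and R.~D. Yates, ``Fading broadcast channels with state information at the receivers,'' \emph{IEEE Trans. Inf. Theory}, vol.~58, no.~6, 2012.

\bibitem{YatesLei} R.~D. Yates and J.~Lei, ``Gaussian fading broadcast channels with CSI only at the receivers: An improved constant gap,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, 2011.

\bibitem{JV} A.~Jafarian and S.~Vishwanath, ``The two-user Gaussian fading broadcast channel,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, 2011.

\bibitem{Farsani} R.~K. Farsani, ``Capacity bounds for wireless ergodic fading broadcast channels with partial CSIT,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, 2013.

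\bibitem{JG} S.~A. Jafar and A.~J. Goldsmith, ``Isotropic fading vector broadcast channels: The scalar upper bound and loss in degrees of freedom,'' \emph{IEEE Trans. Inf. Theory}, vol.~51, no.~3, 2005.

\bibitem{HJSV} C.~Huang, S.~A. Jafar, S.~Shamai, and S.~Vishwanath, ``On degrees of freedom region of MIMO networks without channel state information at transmitters,'' \emph{IEEE Trans. Inf. Theory}, vol.~58, no.~2, 2012.

\bibitem{VV} C.~S. Vaze and M.~K. Varanasi, ``The degree-of-freedom regions of MIMO broadcast, interference, and cognitive radio channels with no CSIT,'' \emph{IEEE Trans. Inf. Theory}, vol.~58, no.~8, 2012.

\bibitem{BPPS} R.~Bustin, M.~Payar\'o, D.~P. Palomar, and S.~Shamai, ``On MMSE crossing properties and implications in parallel vector Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~59, no.~2, 2013.

\bibitem{Costa} M.~H.~M. Costa, ``A new entropy power inequality,'' \emph{IEEE Trans. Inf. Theory}, vol.~31, no.~6, 1985.

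\bibitem{MMPE} A.~Dytso, R.~Bustin, D.~Tuninetti, N.~Devroye, H.~V. Poor, and S.~Shamai, ``On the minimum mean $p$-th error in Gaussian noise channels and its applications,'' arXiv:1607.01461, 2016.

\bibitem{DH} R.~L. Dykstra and J.~E. Hewett, ``Positive dependence of the roots of a Wishart matrix,'' \emph{Ann. Statist.}, vol.~6, 1978.

\bibitem{KR} S.~Karlin and Y.~Rinott, ``Classes of orderings of measures and related correlation inequalities. I. Multivariate totally positive distributions,'' \emph{J. Multivariate Anal.}, vol.~10, 1980.

\bibitem{FKG} C.~M. Fortuin, P.~W. Kasteleyn, and J.~Ginibre, ``Correlation inequalities on some partially ordered sets,'' \emph{Commun. Math. Phys.}, vol.~22, 1971.

\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen, ``Random matrices with complex Gaussian entries,'' \emph{Expo. Math.}, vol.~21, 2003.

\bibitem{Telatar} E.~Telatar, ``Capacity of multi-antenna Gaussian channels,'' \emph{Eur. Trans. Telecommun.}, vol.~10, no.~6, 1999.

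\bibitem{Szego} G.~Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th~ed. American Mathematical Society, 1975.

\bibitem{Gallager} R.~G. Gallager, ``Capacity and coding for degraded broadcast channels,'' \emph{Probl. Peredachi Inf.}, vol.~10, no.~3, 1974.

\end{thebibliography}
\end{document}
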